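\documentclass[12pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sc}{\operatorname{Sc}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\title[Asymptotic Chow-stability]{The obstruction to asymptotic Chow-stability \\
in families, and K-stable manifolds \\ which are Chow-unstable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

Let $(M,L)$ be a polarized algebraic manifold, and let
$$
M_m\;\subset\;\PP(V_m^*),\qquad V_m:=H^0(M,L^m),\quad m\gg 1,
$$
be its image under the Kodaira embedding. If $c_1(L)$ contains a K\"ahler metric of constant scalar curvature (a {\it cscK metric\/}), then by Donaldson \cite{D1} and Mabuchi \cite{M1}, \cite{M2}, the variety $M_m$ is Chow-polystable provided that the obstruction of \cite{M1} vanishes. We shall drop this proviso and let $(M,L)$ deform. The obstruction is a character of the automorphism group, and we show that the Chow-stability of every small deformation, cscK or not, is decided by geometric invariant theory for this character. In particular, it does not depend on $m\gg1$.

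One would like Chow-stability to be eventually independent of $m$ for all manifolds, and to follow from K-stability. We shall disprove both statements, for smooth manifolds with finite automorphism group.

\section{Statement of results}

Let $n=\dim M$, $N_m=\dim V_m$, and let $\hat M_m\in\{\operatorname{Sym}^d V_m^*\}^{\otimes n+1}$ be the Chow form of $M_m$, where $d=\deg M_m$. We call $M_m$ {\it Chow-unstable\/} if the closure of the orbit $\operatorname{SL}(V_m)\cdot\hat M_m$ contains $0$, and {\it Chow-semistable\/} otherwise. It is {\it Chow-polystable\/} if the orbit is closed (this is called stable in \cite{M1}), and {\it Chow-stable\/} if moreover the stabilizer is finite.

Let $G$ be the identity component of the group $\Aut(M,L)$ of bundle automorphisms. It contains the scalars, and we say that $(M,L)$ has {\it finite automorphism group\/} if $G=\C^*$. The group $G$ acts on the line
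$$
\Lambda_m:=(\C\cdot\hat M_m)^{\otimes N_m}\otimes(\det V_m)^{\otimes (n+1)d}
\leqno{(2.1)}
$$
by a character $\chi_m$. This is Mabuchi's obstruction, and its expansion in $m$ gives the invariants of Futaki \cite{Fu} (cf. \cite{DZ}).

Suppose that $c_1(L)$ contains a cscK metric, so that $G$ is reductive. By a {\it slice\/} we mean a smooth $G$-equivariant polarized family $(M_s,L_s)_{s\in S}$ over a reduced affine $G$-scheme $S$ of finite type, whose fibre over a fixed point $o$ is $(M,L)$ with its $G$-action, and which satisfies
$$
\dim G_s=\dim\Aut(M_s,L_s),\qquad s\in S.
\leqno{(2.2)}
$$
The \'etale slice theorem \cite{AHR}, applied to the stack of polarized manifolds, gives a slice containing all small deformations of $(M,L)$. Following King \cite{Ki}, we call $s$ {\it $\chi_m$-semistable\/} if the closure of $G\cdot(s,1)$ in $S\times\C_{\chi_m}$ misses $S\times\{0\}$, and {\it $\chi_m$-polystable\/} if this orbit is closed.

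\medskip
{\bf Theorem A.} \; {\em Assume that $c_1(L)$ contains a cscK metric, and fix a slice. Then there are a $G$-invariant classical neighbourhood $U$ of $o$ and an integer $m_0$ such that, for all $s\in U$ and $m\geq m_0$, the variety $(M_s)_m$ is Chow-semistable (resp. Chow-polystable) if and only if $s$ is $\chi_m$-semistable (resp. $\chi_m$-polystable). Each of these conditions is independent of $m\geq m_0$.}

\medskip
For $s=o$ the condition reads $\chi_m=1$, and we recover the theorem of Donaldson and Mabuchi. It can happen that $\chi_m\neq1$ (\cite{OSY}, \cite{DZ}). In that case, and more generally for extremal metrics, forms of Chow-stability relative to a torus were obtained in \cite{M3}, \cite{Se}, \cite{ST}, \cite{Ha}. Those results concern the manifold which carries the metric. The counterpart of Theorem A for the existence of cscK metrics, where the character is trivial, is due to Sz\'ekelyhidi \cite{Sz1} and Br\"onnle \cite{Br}; see \cite{SeT} for a varying polarization. Theorem A also produces Chow-stable manifolds with no cscK metric:

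\medskip
{\bf Theorem B.} \; {\em Let $c_1,\dots,c_5$ be distinct points on a curve $C$ of genus two. Blow up $C\times\PP^1$ at $(c_1,0)$, $(c_2,0)$, $(c_3,0)$, $(c_4,1)$, $(c_5,\infty)$, and polarize by a line bundle of bidegree $(12,6)$ twisted by $-2(E_1+E_2+E_3)-3(E_4+E_5)$. This surface has finite automorphism group and is Chow-stable for all $m\gg1$, but it is not K-stable and has no cscK metric in its polarization class.}

\medskip
Here {\it K-stable\/} means that every nontrivial normal ample test configuration has positive Donaldson--Futaki invariant. Away from cscK manifolds, the picture of Theorem A breaks down.

\medskip
{\bf Theorem C.} \; {\em Let $0<\alpha<\beta<1$. For each of the following properties, there is a K-stable polarized manifold $(M,L)$ with finite automorphism group, and with no cscK metric in $c_1(L)$, which has that property.

{\rm (a)} $M_m$ is Chow-unstable for all $m\gg1$.

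{\rm (b)} There is an arc $I\subset\mathbb R/\mathbb Z$ of length between $\alpha$ and $\beta$ such that, for each $\epsilon>0$ and all large $m$ with $m/\sqrt2$ at distance at least $\epsilon$ from the ends of $I$, the variety $M_m$ is Chow-unstable if $m/\sqrt2\in I$ and Chow-stable otherwise.

{\rm (c)} $M_m$ is Chow-stable for all $m\gg1$.}

\medskip
In (b), both behaviours have positive density in every arithmetic progression. Hence asymptotic stability along a sequence $m(k)$, as defined in \cite{M1}, really depends on the sequence. Della Vedova and Zuddas \cite{DZ} pointed out that no such example was known. For the relation between K-stability and Chow-stability see \cite{RT}; singular K-polystable varieties with vanishing obstruction which are not asymptotically Chow-semistable are given in \cite{DLY}.

The use of an extremal polynomial with an irrational double root comes from \cite{ACGT}. It underlies Liu's recent example \cite{Liu} of a K-polystable fivefold without cscK metric, whose automorphism group is not discrete. Tian and Zhang \cite{TZ} ask for an example with discrete automorphism group, and mention an unverified candidate which, like ours, is a finite quotient of a projective bundle. Theorem C answers their question. Our proof does not use \cite{Liu}.

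\section{Approximate critical metrics in a family}

In this section we prove Theorems A and B. Put $q=1/m$, and let $\av_\omega$ denote the average with respect to $\omega^n$. The letters $c$, $C$ denote positive constants independent of $m$ and $s$, and $\|A\|$ is the operator norm. We first recall two tools.

For an inner product $H$ on $V_m$ with unitary basis $\{\sigma_i\}$, let $\phi_H=q\log\sum|\sigma_i|^2$, with curvature $\omega_H\in c_1(L)$. Put
$$
Z(H):=m\,\mathcal E(\phi_H)+N_m^{-1}\log\det H,
$$
where $d\mathcal E(\dot\phi)=\av_\omega(\dot\phi)$. The following facts are in \cite{Z}, \cite{PS1}, \cite{D2}, \cite{Mu}. The product $H$ induces a norm on $\Lambda_m$, continuous in families, and $\log\|\cdot\|_H$ is a positive multiple of $Z(H)$ plus a constant. The function $Z$ has a critical point if and only if $M_m$ is Chow-polystable. For a self-adjoint $A$, put $H_t=H(e^{-tA}\cdot,\cdot)$ and $f_A=\sum\langle A\sigma_i,\sigma_i\rangle/\sum|\sigma_i|^2$, and define $\mu_H$ by $\tr(A\mu_H)=\av_{\omega_H}f_A$. Let $\xi$ be the vector field generated by $A$ on the projective space, so that $|\xi|^2=f_{A^2}-f_A^2$, and let $\xi^\top,\xi^\perp$ be its parts tangent and normal to $M_m$. Then at $t=0$,
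$$
\frac{d}{dt}Z(H_t)=\tr(A\mu_H)-\frac{\tr A}{N_m},\qquad
\frac{d^2}{dt^2}Z(H_t)=\av_{\omega_H}|\xi^\perp|^2.
\leqno{(3.1)}
$$

Let $\lambda$ be a one-parameter subgroup of $\operatorname{GL}(V_m)$, diagonal in a basis with weights $\lambda_i$ of mean $\bar\lambda$. For $\sigma\in V_{km}$, let $w(\sigma)$ be the largest $t$ such that $\sigma$ is a combination of monomials of weight $\geq t$ in this basis. Let $e(\lambda)$ be the limit of $1/k$ times the mean weight on $V_{km}$. Then $e(\lambda)-\bar\lambda$ is the {\it Chow weight\/} in the Hilbert--Mumford criterion. If $A$ is the $H$-self-adjoint operator defining the same filtration as $\lambda$, then $e(\lambda)$ is the slope at infinity of the convex function $m\mathcal E(\phi_{H_t})$. Hence
$$
e(\lambda)\;\geq\;\tr(A\mu_H).
\leqno{(3.2)}
$$

Secondly, let $\omega=c_1(L;h)>0$ and let $\theta$ be a real function. Let $H(h,\theta)$ be the $L^2$ product for $h^m$ and the volume form $(1+q\theta)^{-1}\omega^n$, with unitary basis $\{\sigma_i\}$, and let $T(f)$ be the Toeplitz operator of a function $f$. Then
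$$
K(q,h,\theta):=\frac{n!}{m^n}\sum\|\sigma_i\|_h^2=1+q\,\{\Sc(\omega)/2+\theta\}+\cdots
\leqno{(3.3)}
$$
has a complete expansion in $C^\infty$, whose coefficients are differential expressions in $\omega$ and $\theta$, and
$$
\tr T(f)T(f')=N_m\{\av_\omega(ff')+o(1)\}.
\leqno{(3.4)}
$$
Both are uniform when the complex structure, the metric and the functions vary in compact families \cite{DLM}.

\medskip
Now take a slice, and let $\omega_0=c_1(L;h_0)$ be cscK. Embed $S$ as a closed invariant subset of a representation of $G$, with $o$ at the origin and with a norm invariant under a maximal compact subgroup. Put $S_\rho=\{s\in S;|s|\leq\rho\}$. For small $\rho$, we trivialize the family differentiably over $S_\rho$. Smoothness in $s$ will mean smoothness on the ambient vector space. Let $\Theta\subset C^\infty(M,\mathbb R)$ be the kernel of the Lichnerowicz operator $D_0$ of $\omega_0$; it contains the constants. The following extends the construction of \cite{D1}, \cite{M1}. For $s=o$, similar approximations appear in \cite{Se}, \cite{ST}, \cite{Ha}.

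\medskip
{\bf Lemma 1.} \; {\em For small $\rho$, there are metrics $h_s$ on $L_s$ with $h_o=h_0$, and functions $\varphi_{k,s}\in\Theta^\perp$, $\theta_{k,s}\in\Theta$, all smooth in $s\in S_\rho$, such that for every $\ell\geq0$,
$$
h_s(\ell):=h_s\exp(-\Sigma_{k=1}^\ell q^k\varphi_{k,s}),\qquad \theta_s(\ell):=\Sigma_{k=0}^\ell q^k\theta_{k,s}
$$
satisfy $K(q,h_s(\ell),\theta_s(\ell))=1+O(q^{\ell+2})$ in every $C^j$-norm, uniformly in $s$.}

\medskip
{\rm Proof}: Extend $h_0$ to a smooth family $h'_s$, and consider the map
$$
\Theta^\perp\oplus\Theta\ni(\varphi,\theta)\;\mapsto\;\Sc(c_1(L_s;h'_se^{-\varphi}))/2+\theta .
$$
At $s=o$, $\varphi=0$, its derivative $-D_0\varphi/2+\theta$ is an isomorphism of H\"older spaces. The implicit function theorem gives a zero, hence $h_s$ and $\theta_{0,s}$, and the derivative there is still invertible. By (3.3), the coefficient of $q^{k+1}$ in $K$ is this derivative applied to $(\varphi_{k,s},\theta_{k,s})$, plus terms determined at earlier stages. So we can solve inductively. \qed

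\medskip
Fix $\ell=n+1$, and put $\omega_s=c_1(L_s;h_s)$ and $H_s=H(h_s(\ell),\theta_s(\ell))$. For $\delta>0$, let $\Sigma_s$ be the set of products $H=H_s(e^{-A}\cdot,\cdot)$ with
$$
\|A\|\leq\delta,\qquad \tr AT(\theta)=0\quad\text{for all }\theta\in\Theta.
\leqno{(3.5)}
$$

{\bf Lemma 2.} \; {\em If $\rho$ and $\delta$ are small and $m$ is large, the following hold for all $s\in S_\rho$ and $H\in\Sigma_s$.

{\rm (i)} $Z(H)\geq Z(H_s)-Cq$, and $Z(H)>Z(H_s)$ if $\|A\|=\delta$.

{\rm (ii)} If $|s|<\rho$ and $\|A\|<\delta$, then every inner product close to $H$ lies in $g^*\Sigma_{gs}$ for some $g\in G$ with $|gs|<\rho$.}

\medskip
{\rm Proof}: (i) By Lemma 1,
$$
\mu_{H_s}=\frac{n!\,q^n}{c_1(L)^n}\;T\big(1+q\theta_s(\ell)+O(q^{n+3})\big).
$$
Since $T(1)$ is the identity, (3.1) and (3.5) show that the first derivative of $Z$ at $H_s$ in the direction $A$ is $O(q^{n+3}\|A\|)$.

For the second derivative we follow Phong and Sturm \cite{PS2}. Write $f=f_A$ and $\omega=\omega_{H_s}$; this metric is $C^\infty$-close to $\omega_0$. We have $\xi^\top=q\operatorname{grad}_\omega f$. As $\xi$ is holomorphic, $|\bar\partial\xi^\top|$ is at most $|\xi^\perp|$ times the norm of the second fundamental form of the embedding. That norm is bounded by the Gauss equation, because the induced metric $m\omega$ has bounded scalar curvature. Thus $|\bar\partial\operatorname{grad}_\omega f|\leq Cm|\xi^\perp|$. By (3.5), $f$ is orthogonal to $\Theta$ for a measure close to $\omega_0^n$. The elliptic estimate for $\bar\partial\operatorname{grad}_{\omega_0}$, whose real kernel is $\Theta$, survives these small perturbations and gives $\|f\|_{W^{1,2}}\leq Cm\|\xi^\perp\|_{L^2}$. Hence
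$$
c\,q^n\|A\|^2\leq\tr(A^2\mu_{H_s})=\av_\omega(f^2+|\xi^\top|^2+|\xi^\perp|^2)\leq Cm^2\av_\omega|\xi^\perp|^2.
$$
For $0\leq t\leq1$, the Fubini--Study metrics of $H_s(e^{-tA}\cdot,\cdot)$ on the projective space are uniformly equivalent. So are the induced volume forms, and the quotient norms on the normal bundle. By (3.1),
$$
Z(H)-Z(H_s)\;\geq\; c\,q^{n+2}\|A\|^2-Cq^{n+3}\|A\|,
$$
and (i) follows.

(ii) For $g$ near $1$, put $H_g=g^*H_{gs}$, and let $Q_{g,\theta}$ be the pull-back by $g$ of the Hermitian form $H_{gs}(T(\theta)\cdot,\cdot)$. A product $H'$ near $H$ lies in $g^*\Sigma_{gs}$ if and only if
$$
R_\theta(g,H'):=\tr\{\log(H'^{-1}H_g)\,H_g^{-1}Q_{g,\theta}\}=0\quad\text{for all }\theta\in\Theta.
$$
Differentiate along $g=\exp(t\zeta)$, $\zeta\in\operatorname{Lie}G$, and write $g^*h_{gs}(\ell)=h_s(\ell)e^{-t\psi_\zeta+O(t^2)}$. In an $H_s$-unitary basis, $\dot H_g=-mT(\psi_\zeta)+O(1)$ and $\dot Q_{g,\theta}=O(m)$ in operator norm. By (3.4),
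$$
\dot R_\theta(1,H)=-mN_m\{\av_{\omega_s}(\psi_\zeta\theta)+O(\delta)+o(1)\}.
$$
At $s=o$, $q=0$, the map $\zeta\mapsto\psi_\zeta$ sends $\operatorname{Lie}G$ onto $\Theta$. Therefore $g\mapsto R(g,H)\in\Theta^*$ is a submersion at $g=1$, and the implicit function theorem gives (ii). \qed

\medskip
Fix such $\rho$ and $\delta$. For $\rho'<\rho$, the set $U:=\{s;\inf_g|gs|<\rho'\}$ is open and invariant. It contains $\overline{Gs}$ whenever it contains $s$, since by the Kempf--Ness theorem the minimum of the norm on $\overline{Gs}$ is attained on the closed orbit.

\medskip
{\bf Lemma 3.} \; {\em If $\rho'$ is small, there is $\epsilon>0$ such that, for all large $m$ and all $s\in U$ with $|s|=\rho$, some $g\in G$ satisfies $|gs|<\rho$ and $Z(g^*H_{gs})\leq Z(H_s)-\epsilon$.}

\medskip
{\rm Proof}: Let $\mathcal K$ be the K-energy, normalized by $d\mathcal K(\dot\phi)=-\frac12\av_\omega\{\dot\phi(\Sc-\overline{\Sc})\}$. By (3.3), the derivative of $N_m^{-1}\log\det H(h,0)$ is $-m\av_\omega(\dot\phi)+d\mathcal K(\dot\phi)+O(q)$. Hence, as in \cite{D2},
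$$
Z(g^*H_{gs})-Z(H_s)=\mathcal K(g^*\omega_{gs})-\mathcal K(\omega_s)+O(q),
\leqno{(3.6)}
$$
uniformly for $g$ in a finite set and $s,gs\in S_\rho$.

Suppose first that $|s|=\rho$ and $o\in\overline{Gs}$. Then $\lambda(t)s\to o$ as $t\to0$ for some one-parameter subgroup $\lambda$. This gives a test configuration for $M_s$ with central fibre $M$ and zero Donaldson--Futaki invariant. By (2.2) it is not a product. Since cscK manifolds are K-polystable \cite{BDL}, $\omega_s$ is not cscK, so that $\mathcal K(\omega')<\mathcal K(\omega_s)$ for some metric $\omega'$ on $M_s$. Put $g_\tau=\lambda(e^{-\tau})$ and $\omega^\tau=g_\tau^*\omega_{g_\tau s}$ for $\tau\gg1$. This path has bounded speed in the space of K\"ahler potentials, and $\Sc(\omega^\tau)-\overline{\Sc}=O(e^{-\tau})$. Chen's inequality \cite{Ch} gives
$$
\mathcal K(\omega^\tau)\leq\mathcal K(\omega')+C\operatorname{dist}(\omega',\omega^\tau)\,\|\Sc(\omega^\tau)-\overline{\Sc}\|_{L^2}\;\to\;\mathcal K(\omega')
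$$
(cf. \cite{To}). So $|gs|<\rho$ and $\mathcal K(g^*\omega_{gs})<\mathcal K(\omega_s)$ for some $g$.

These inequalities are open in $s$. By compactness, finitely many $g$ serve, with a uniform gap, on a neighbourhood in $\{|s|=\rho\}$ of the set of points just considered. The complement of this neighbourhood has compact image in $S/\!/G$, not containing the image of $o$. It therefore misses $U$ for small $\rho'$, and (3.6) completes the proof. \qed

\medskip
{\rm Proof of Theorem A}: The lines (2.1) form a $G$-line bundle $\Lambda_m$ on $S$. By \cite{KM}, for all $m\gg 1$ it is a product of powers of finitely many fixed $G$-line bundles, with exponents polynomial in $m$. Each of these has a semi-invariant section not vanishing at $o$. Shrinking $S$ at the outset, we may thus assume that $\Lambda_m=S\times\C_{\chi_m}$ for all $m\gg1$.

Let $s\in U$ be $\chi_m$-polystable, and take $0\neq\eta_0\in\Lambda_{m,s}$. We minimize $\|\eta\|_H$ over all pairs $(\eta,H)$, where $\eta\in G\eta_0$ lies over a point $s'\in S_\rho$ and $H\in\Sigma_{s'}$. The orbit $G\eta_0$ is closed and the union of the $\Sigma_{s'}$ is compact, so the minimum is attained. By Lemma 2 (i) and Lemma 3, a minimizer has $\|A\|<\delta$ and $|s'|<\rho$. Since $\|g\eta\|_{H'}=\|\eta\|_{g^*H'}$, Lemma 2 (ii) shows that $H$ is a local minimum of $Z$. Hence $(M_s)_m\cong(M_{s'})_m$ is Chow-polystable. If $s\in U$ is only $\chi_m$-semistable, then $\overline{Gs}\subset U$ contains a $\chi_m$-polystable point, and $(M_s)_m$ is Chow-semistable by openness.

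Conversely, suppose that $g_k\eta_0\to\eta'\in\Lambda_{m,s'}$. Trivializing the bundle of sections near $s'$, we see that $\eta'$ lies in the closure of the $\operatorname{GL}(V_m)$-orbit of $\eta_0$. If $(M_s)_m$ is Chow-semistable, then $\eta'\neq0$, so $s$ is $\chi_m$-semistable and $\chi_m(G_s)$ is finite. If it is Chow-polystable, then moreover $(M_{s'})_m\cong(M_s)_m$. By (2.2), $\dim G_{s'}=\dim G_s$. Hence $s'\in Gs$, and so $\eta'\in G\eta_0$.

Finally, by \cite{Ki}, $s$ is $\chi_m$-semistable if and only if $\langle\chi_m,\lambda\rangle\leq0$ whenever $\lim_{t\to0}\lambda(t)s$ exists. It is $\chi_m$-polystable if, in addition, equality forces the limit to lie in $Gs$. Conjugated into a maximal torus, these $\lambda$ fill out rational polyhedral cones, from a finite list independent of $s$. On each generator of each cone, $\langle\chi_m,\lambda\rangle$ is a polynomial in $m$, and its sign is eventually constant. So both conditions are independent of $m\gg1$. \qed

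\medskip
{\rm Proof of Theorem B}: For $s\in\C$, let $(M_s,L_s)$ be defined as in the statement, with $(c_4,1/s)$ in place of $(c_4,1)$. The surface $M_0$ has automorphism group with identity component $\C^*$, while $M_s\cong M_1$ has no holomorphic vector fields for $s\neq0$. The effective cone of $M_0$ is generated by the two fixed sections and the components of fibres, and $L_0$ is positive on these. So all $L_s$ are ample.

Sections of $L_0^m$ split according to their order $k\in[0,6m]$ along $C\times\{0\}$, and the $k$-th summand has dimension $12m-1-3(2m-k)_+-2(k-3m)_+$. Summing, we find that $N_m=57m^2-1$ and that $k-3m$ has total $-4m^3$. The Chow weight of $k$ is therefore
$$
\frac{4m^3}{57m^2-1}-\frac{4m}{57}\;=\;\frac{4m}{57(57m^2-1)}\;>\;0.
\leqno{(3.7)}
$$
This tends to $0$, so the Futaki invariant of $(M_0,L_0)$ vanishes. Also $c_1(M_0)\cdot L_0=0$. By LeBrun and Singer \cite[\S3]{LS}, on a blown-up ruled surface of genus $\geq2$ whose automorphism group has identity component $\C^*$, a K\"ahler class with these two properties contains a scalar-flat metric. Thus our family is a slice.

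The family is also the test configuration of $M_1$ given by the order along $C\times\{0\}$. By (3.7), every $s\neq0$ is $\chi_m$-polystable, and Theorem A gives Chow-stability. This test configuration is nontrivial and has zero Donaldson--Futaki invariant, so $M_1$ is not K-stable and has no cscK metric \cite{BDL}. \qed

\section{Proof of Theorem C}

{\it Step 1: The manifolds.} Take finitely many polarized manifolds $(Y_i,\OO(1))$, each with a K\"ahler--Einstein metric in the polarization class and without holomorphic vector fields, and integers $a_i\geq2$. Let $E$ be an elliptic curve with a translation $\varepsilon$ of order two, and let $\OO_E(1)$ be the pull-back of a line bundle of degree one on $E/\varepsilon$. On $B:=E\times\prod_i(Y_i\times Y_i)$, put
$$
L_B:=\OO_E(1)\otimes\bigotimes\nolimits_i\OO(a_i,a_i),\qquad \A:=\bigotimes\nolimits_i\OO(1,-1).
$$
Let $\varpi:X=\PP(\OO\oplus\A)\to B$ have the two sections $D_\pm$, and polarize $X$ by $L_X:=\varpi^*L_B\otimes\OO(D_++D_-)$. Then
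$$
H^0(X,L_X^m)=\bigoplus_{|j|\leq m}V_{m,j},\qquad V_{m,j}:=H^0(B,L_B^m\otimes\A^j),
$$
where elements of $V_{m,j}$ vanish to order $m\pm j$ along $D_\mp$. Combining $\varepsilon$ with the exchange of the two copies of each $Y_i$, we obtain a free involution $\iota$ of $(X,L_X)$, which exchanges $D_\pm$ and maps $V_{m,j}$ to $V_{m,-j}$. We set
$$
(M,L):=(X,L_X)/\iota .
$$
Since $H^0(B,\A^{\pm1})=0$, the Euler field spans the holomorphic vector fields on $X$ which lift to $L_X$. It is reversed by $\iota$, so $(M,L)$ has finite automorphism group. By \cite{D1}, and because a product of critical metrics is critical,
$$
(B,L_B^m\otimes\A^j)\ \text{ is Chow-stable for }m\gg1\text{ and }|j|\leq m.
\leqno{(4.1)}
$$

Up to a factor independent of $j$, we have $\dim V_{m,j}=P(j/m,q)$, where $P(z,q)=\sum_kP_k(z)q^k$ is a polynomial, even in $z$, with $P_0>0$ on $[-1,1]$. For $y\in q\mathbb Z\cap[-1,1]$, put
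$$
W(y,q):=\frac{\sum_{|j|\leq m}(jq-y)_+P(jq,q)}{\sum_{|j|\leq m}P(jq,q)}-\frac{\int_{-1}^1(z-y)_+P_0\,dz}{v},\qquad v:=\int_{-1}^1P_0\,dz.
$$
By the Euler--Maclaurin formula, $W=\sum_{k\geq1}F_k(y)q^k$ is an even polynomial in $y$, with coefficients rational in $q$, and it vanishes at $y=1$. The polynomial $F_k$ depends continuously on $P_0,\dots,P_k\in C^\infty[-1,1]$. In particular, $F_1$ is the unique even function which, for some constant $c'$, solves
$$
vF_1''=P_1-c'P_0,\qquad F_1(1)=0,\qquad vF_1'(1)=-P_0(1)/2.
\leqno{(4.2)}
$$

\medskip
{\it Step 2: Choice of the factors.} Put $y_0=1/\sqrt2$.

\medskip
{\bf Lemma 4.} \; {\em The $Y_i$ and $a_i$ can be so chosen that
$$
F_1(y_0)=F_1'(y_0)=F_2(y_0)=0,
\leqno{(4.3)}
$$
$$
F_1>0\ \text{ on }[0,1)\setminus\{y_0\},\qquad F_1''(y_0)>0,\qquad F_1'(1)<0,
\leqno{(4.4)}
$$
and that $D:=\{(F_2')^2-2F_1''F_3\}/(F_1'')^2$, evaluated at $y_0$, lies in any prescribed open interval.}

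\medskip
{\rm Proof}: Factors of $P$ independent of $z$ do not affect $W$. Up to such a factor, an integer $a$ and a manifold of dimension $n'$ with Hilbert polynomial $\mathrm{const}\cdot x^{n'}\exp(\sum_i\kappa_ix^{-i})$ contribute
$$
(1-z^2/a^2)^{n'}\exp\Big(\sum\nolimits_i\kappa_i\,b_i(z)\,q^i\Big)
$$
to $P$, where
$$
b_i(z)=(a+z)^{-i}+(a-z)^{-i}-2a^{-i}=i(i+1)a^{-i-2}\{z^2+O(a^{-2})\}.
$$
We claim that such contributions can be made to converge to
$$
1+\beta' z^2q^k\quad\text{modulo }q^{k+1},
\leqno{(4.5)}
$$
for $k=1$ and any $\beta'>0$, and for $k=2,3$ and any $\beta'\neq0$. For $k=1$, take the Fermat cubic of dimension $n'$, which is K\"ahler--Einstein \cite{AGP} and has $\kappa_1=n'(n'-1)/2$, and let $a\to\infty$ with $n'^2/a^3\to\beta'$. For $k=2,3$, take a smooth hypersurface of degree $d\to\infty$ in $\PP^{n'+1}$. Then $\kappa_i/d^i$ tends to the coefficient of $u^i$ in
$$
\log\frac{1-(1-u)^{n'+1}}{(n'+1)u}=-\frac{n'}2u+\frac{n'(n'-4)}{24}u^2+\frac{n'(n'-2)}{24}u^3+\cdots.
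$$
The last two coefficients are negative for $n'=1$ and positive for $n'=5$. Choose $n'$ according to the sign of $\beta'$, and let $d^k/a^{k+2}$ tend to the appropriate positive limit. Then $d^i/a^{i+2}\to0$ for $i<k$, and the claim follows.

A curve of genus $g\geq2$ has $\kappa_i=-\gamma^i/i$, where the parameter $\gamma=(g-1)/\deg\OO(1)$ can be any positive rational number. We begin with the following factors: one curve with parameter $\gamma$ and $a=2$; a Fermat cubic approximating (4.5) with $k=1$, $\beta'=91$; and eight curves with parameters $\tau\pm u_1,\dots,\tau\pm u_4$ and a common large value $a=b$. Modulo $q^4$, $P$ depends on the $u_i$ only through $\varrho:=\sum u_i^2$. For the moment, we regard $\gamma,\tau,\varrho$ as real unknowns.

The first two equations in (4.3) are affine-linear in $(\gamma,\tau)$ and do not involve $\varrho$. Put $t=91-16\tau/b^3$. In the limit we have
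$$
P_0=4-z^2,\qquad P_1=-4\gamma+tz^2(4-z^2).
$$
For $\gamma=2319/8$ and $t=90$, (4.2) is solved by $c'=-288$ and
$$
vF_1=3(1-y^2)(y^2-1/2)^2,
$$
which satisfies (4.4). The limiting system is nondegenerate. Indeed, the difference of two solutions $F_1$ has degree $\leq6$ and double zeros at $\pm1,\pm y_0$; so it is zero, and then $t,c',\gamma$ agree. We can therefore fix the cubic and $b$ so that the system is nondegenerate and its solution satisfies $\gamma,\tau>0$ and (4.4).

Let $f$ be even and strictly increasing on $[0,1]$. Adding $fP_0$ to $P_k$ adds to $F_k(y_0)$ the covariance of $f$ and $(|z|-y_0)_+/2$ for the measure $P_0dz/v$, and this covariance is positive. Taking $f=b_2$, we see that $F_2(y_0)$ is affine in $\varrho$ with nonzero slope. Thus (4.3) is a nondegenerate triangular system for $(\gamma,\tau,\varrho)$. Taking $f=z^2$, we see that a suitable multiplier (4.5) with $k=2$ makes $F_2(y_0)$ vanish at $\varrho=\tau^2/2$. Fix a hypersurface approximating this multiplier so well that the solution of (4.3) still satisfies (4.4), $\gamma,\tau>0$ and $0<\varrho<\tau^2$. In the same way, a multiplier (4.5) with $k=3$ gives $F_3(y_0)$ any value without changing $F_1$, $F_2$. A further hypersurface approximating it puts $D$ in the prescribed interval, and preserves the inequalities. (A factor with $\beta'=0$ is simply omitted.)

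The $F_k$ are even and $y_0^2$ is rational. Hence the equations (4.3), with the second one multiplied by $y_0$, have rational coefficients, and their solution $(\gamma,\tau,\varrho)$ is rational. By Lagrange's theorem, $\varrho=\sum u_i^2$ with rational $u_i$, and $|u_i|<\tau$. So the required curves exist. \qed

\medskip
Let $m\gg1$ and $0\leq j<m$. By (4.4) and $W(1,q)=0$, we have $W(j/m,q)>0$ unless $j/m$ is near $y_0$. There we put $u=j-my_0$. By (4.3) and (4.4), $m^3W\geq cu^2-C|u|-C$, and for bounded $u$,
$$
m^3\,W(j/m,q)=\tfrac12F_1''(y_0)u^2+F_2'(y_0)u+F_3(y_0)+O(q).
\leqno{(4.6)}
$$
This quadratic is everywhere positive if $D<0$, and is negative exactly on an interval of length $2\sqrt D$ if $D>0$. We choose $D>1/4$ for (a), $\alpha^2/4<D<\beta^2/4$ for (b), and $D<0$ for (c). These three properties then follow from the next assertion, which is proved in Step 5.

\medskip
$(*)$ {\em For $m\gg1$, $M_m$ is Chow-stable if $W(j/m,q)>0$ for all $|j|<m$, and is Chow-unstable if $W(j/m,q)<0$ for some $j$.}

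\medskip
This is analogous to the criteria of \cite{On} and \cite{DLY} for toric and spherical varieties. Our base is not homogeneous, and we use Okounkov bodies instead, as in \cite{Sz2}.

\medskip
{\it Step 3: A lower bound for Chow weights.} Let $\lambda$ be a one-parameter subgroup of $\operatorname{GL}(H^0(X,L_X^r))$, $r\gg1$, and let $w$ be the weight function which it generates in all degrees $m$ divisible by $r$. For a section $\sigma=\sum\sigma_j$, let $j(\sigma)$ be the least $j$ with $\sigma_j\neq0$, and call $\sigma_{j(\sigma)}$ its leading term. Choose an admissible flag in each factor of $B$, let $\nu_B$ be the valuation of the product flag, and put $\nu(\sigma)=(j(\sigma),\nu_B(\sigma_{j(\sigma)}))$. Up to the shift $(m,0)$, this is the valuation of a flag centred at a point of $D_-$, and that point can be prescribed. By the K\"unneth formula, the Okounkov body of $X$ is
$$
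\Delta=\{(z,(l_i(z)x_i)_i)\,;\ |z|\leq1,\ x_i\in\Delta_i\}.
$$
Here $i$ runs over all factors of $B$, the $\Delta_i\ni0$ are their Okounkov bodies, and $l_i(z)$ is $a_i\pm z$, or $1$ for $E$. In the coordinates $(z,x)$, Lebesgue measure is proportional to $P_0(z)\,dz\,dx$.

Let $\Phi:\Delta\to\mathbb R$ be the concave transform of $w$. Its value at a point is the supremum of those $t$ for which the point lies in the closure of $\{\nu(\sigma)/m\,;\,w(\sigma)\geq tm\}$. It is bounded, concave and upper semicontinuous, and it pushes normalized Lebesgue measure forward to the limit distribution of $w/m$ (\cite{BC}). Let $\bar\Phi(z)$ be the mean of $\Phi$ over the slice of $\Delta$ at $z$. The point is that {\it $\bar\Phi$ is concave\/} and continuous on $[-1,1]$, since $z\mapsto(z,(l_i(z)x_i)_i)$ is affine for each fixed $x$.

Define the weight of an element of $V_{m,j}$ as the largest weight of a section having it as leading term. These weights are again superadditive under multiplication. Let $\bar w_{m,j}$ be their mean, and let $e_{m,j}$ be the invariant $e$ of this filtration for $(B,L_B^m\otimes\A^j)$. The concave transform of the filtration which it generates is dominated, after rescaling by $m$, by $\Phi(j/m,\cdot)$. Together with (4.1), this gives
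$$
m\bar\Phi(j/m)\;\geq\; e_{m,j}\;\geq\;\bar w_{m,j},
\leqno{(4.7)}
$$
and the second inequality is strict unless the weights on $V_{m,j}$ are all equal.

Let $\Ch_m$ be $m$ times the mean of $\Phi$, minus the mean weight in degree $m$. For $m=r$ this is the Chow weight of $\lambda$. The function $\bar\Phi$ dominates its linear interpolation at the points $j/m$. The latter is an affine function minus $\sum_{|j|<m}c_{m,j}(z-j/m)_+$, with $c_{m,j}\geq0$. Since $P$ is even, an affine function has the same discrete and continuous means. Hence
$$
\Ch_m\;\geq\; m\sum_{|j|<m}c_{m,j}W(j/m,q)+\sum_{|j|\leq m}\frac{\dim V_{m,j}}{h^0(L_X^m)}\,\{m\bar\Phi(j/m)-\bar w_{m,j}\},
\leqno{(4.8)}
$$
with equality only if $\bar\Phi$ equals its interpolation.

\medskip
{\it Step 4: Rigidity.}

\medskip
{\bf Lemma 5.} \; {\em Let $w$ be $\iota$-invariant. Suppose that, for every choice of flags, $\Phi=\bar\Phi(z)$ in the interior of $\Delta$, and $\bar\Phi$ is piecewise affine with no rational break point in $(-1,1)$. Then $\Phi$ is constant.}

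\medskip
{\rm Proof}: By concavity and semicontinuity, $\Phi=\bar\Phi$ on all of $\Delta$. Let $\sigma_i$ be the basis diagonalizing $\lambda$, with weights $rt_i$, and put $t_{\max}=\max t_i$. Call $\sigma_i$ a {\it top section\/} if $t_i=t_{\max}$, and let $\mathrm{Bs}$ be the common zero set of the top sections. A section of weight $\geq(t_{\max}-\epsilon)m$ is a combination of monomials, in each of which all but $O(\epsilon m)$ factors are top sections. This has two consequences.

First, the leftmost maximum point of $\bar\Phi$ is the least value of $j(\sigma_i)/r$ over top sections. It is rational, so it is not a break point, and it must be $\pm1$. It is not $1$, because the span of the top sections is $\iota$-invariant and so is not contained in $V_{r,r}$. Thus $\bar\Phi$ is non-increasing and $\bar\Phi(-1)=t_{\max}$.

Secondly, suppose that the flag is centred at a point of $\mathrm{Bs}\cap D_-$. Then, for small $\epsilon$, sections of weight $\geq(t_{\max}-\epsilon)m$ have multiplicity $\geq m/2r$ at this point. This forces $\Phi(-1,0)<t_{\max}$, a contradiction. Hence $\mathrm{Bs}$ misses $D_-$, and by symmetry it misses $D_+$. So $\varpi^*\A$ is trivial on $\mathrm{Bs}$. As $\A$ is not numerically trivial, $\varpi(\mathrm{Bs})\neq B$.

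Let $t_*$ be the largest $t$ such that the $\sigma_i$ with $t_i\geq t$ have no common zero. The section ring of $L_X^r$ is finite over the algebra which these generate, so $w\geq mt_*-C$ in degree $m$. If $t_*=t_{\max}$, then $\Phi$ is constant. Suppose that $t_*<t_{\max}$. Sections of weight $\geq(t_*+\epsilon)m$ vanish to order $\geq c\epsilon m$ at a common zero of the $\sigma_i$ with $t_i>t_*$. They therefore form a subspace whose relative dimension stays away from $1$. It follows that $\bar\Phi(1)=\min\Phi\leq t_*$.

On the other hand, for large $m$ there is $0\neq\sigma\in V_{m,m}$ vanishing to high order along $\varpi(\mathrm{Bs})$. By the Nullstellensatz and Serre vanishing, we can take it of the form $\sum\sigma_i\sigma_i'$ with top sections $\sigma_i$. Then $w(\sigma^k)\geq k\{rt_{\max}+(m-r)t_*\}-C$ for all $k$. Since $j(\sigma)=m$, we get $\bar\Phi(1)>t_*$, a contradiction. \qed

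\medskip
{\it Step 5: Proof of $(*)$.} Write $X=X'\times E$. Then $H^0(X,L_X^m)=(V'_+\oplus V'_-)\otimes(U_+\oplus U_-)$, split into the eigenspaces of the involutions on the two factors, and
$$
H^0(M,L^m)=(V'_+\otimes U_+)\oplus(V'_-\otimes U_-).
$$
The spaces $U_\pm$ are complete linear systems of degree $m$ on $E/\varepsilon$. Let $\Gamma$ be the group of automorphisms of $(E,\OO_E(m))$ which cover translations and commute with $\varepsilon$. It acts on $(M,L^m)$. It acts on $U_\pm$ through the full theta groups, hence irreducibly, and the two representations are distinguished by $\varepsilon$. By the criterion of Luna and Kempf (\cite{Lun}, \cite{Ke}), polystability can be tested under the centralizer of $\Gamma$. So it suffices to consider $\lambda_M=(\lambda_+\otimes1)\oplus(\lambda_-\otimes1)$.

Put $\lambda=(\lambda_+\oplus\lambda_-)\otimes1$, acting on $H^0(X,L_X^m)$; it commutes with $\iota$. Since $\dim U_+=\dim U_-$, the mean weights of $\lambda$ and $\lambda_M$ agree. Since both $U_\pm$ are base point free, the potentials $\phi_{H_t}$ on $X$ defined by $\lambda$ and $\lambda_M$ differ by an amount bounded independently of $t$. Hence $e(\lambda)=e(\lambda_M)$, and the Chow weights agree.

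Suppose that all $W(j/m,q)$ are positive, and take $r=m$. By (4.7) and (4.8), $\Ch_m\geq0$. If $\Ch_m=0$, then for every choice of flags $\bar\Phi$ is affine, and all weights on $V_{m,j}$ equal $m\bar\Phi(j/m)$. Then $\Phi\geq\bar\Phi$ on the slices $z=\pm1$, hence everywhere by concavity, and so $\Phi=\bar\Phi$ in the interior. By Lemma 5, $\Phi$ is constant, and $\lambda$ is scalar. Thus $M_m$ is Chow-polystable, and it is Chow-stable because the automorphism group is finite.

For $y=|j|/m$, let $\lambda$ have weight $-(|i|-|j|)_+$ on $V_{m,i}$. It is of the above form, with $\Phi=-(|z|-y)_+$ and Chow weight $2mW(y,q)$. This completes the proof of $(*)$.

For a fixed rational $y\in(0,1)$, the same weights in all sufficiently divisible degrees define a test configuration of $M$, with Donaldson--Futaki invariant $2\lim\Ch_m=4F_1(y)$. As $y\to y_0$, this tends to $0$, while the limit distribution of the weights does not approach a point mass. So $(M,L)$ is not uniformly K-stable, and by \cite{BDL}, \cite{BHJ2} there is no cscK metric in $c_1(L)$.

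\medskip
{\it Step 6: K-stability.} Let $\mathcal M$ be a normal ample test configuration of $(M,L)$ with Donaldson--Futaki invariant $\leq0$. We show that it is trivial. Normalized base change preserves this inequality \cite{BHJ1}. So we may assume that both $\mathcal M$ and its normalization $\mathcal X$ in $X\times\C^*$ have reduced central fibre. Then $\mathcal X\to\mathcal M$ is \'etale in codimension one, and by the intersection formula \cite{BHJ1} the two invariants agree. The filtration $w$ of $\mathcal X$ is $\iota$-invariant and is generated in some degree $r$, and $\lim\Ch_m\leq0$ as $m\to\infty$ through multiples of $r$. It suffices to prove that $\Phi$ is constant, since a normal test configuration whose limit distribution is a point mass is trivial \cite{BHJ1}.

We have $mW\to F_1$ uniformly, and $W\geq0$ near $\pm1$. The measures $\sum c_{m,j}\delta_{j/m}$ converge to $-\bar\Phi''$ on $(-1,1)$. So the first term on the right of (4.8) has lower limit at least $\int F_1\,d(-\bar\Phi'')\geq0$, and the second term is nonnegative by (4.7). By (4.4), $\bar\Phi$ is piecewise affine with break points only at the irrational numbers $\pm y_0$, and the second term tends to $0$. In view of Lemma 5, it remains to deduce that $\Phi=\bar\Phi$ in the interior of $\Delta$.

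Suppose not. Then there are a rational $z_0=j_1/m_1\in(-1,1)$, with $r|m_1$, and numbers $t_1<t<\bar\Phi(z_0)$, such that $\Phi(z_0,\cdot)<t_1$ on an open subset of the slice. The elements of weight $\geq km_1t_1$ in $V_{km_1,kj_1}$, $k\geq0$, form a graded subalgebra whose volume is less than that of the whole section ring. After moving $t_1$ slightly, this subalgebra either vanishes in positive degrees or contains an ample series \cite{BC}. We now use a theorem of Boucksom \cite[Appendix]{Sz2}: a graded subalgebra containing an ample series, and of less than full volume, vanishes in degree $k$ to order $\geq ck$ at some fixed point $p$. The following then holds for small $\eta>0$ and large $m$:
$$
\text{if $|j/m-z_0|<\eta$, elements of $V_{m,j}$ of weight $\geq tm$ vanish to order $\geq cm$ at $p$.}
\leqno{(4.9)}
$$
Indeed, multiplication by an element of a suitable $V_{m',j'}$, $m'\leq C\eta m$, not vanishing at $p$, carries them into the subalgebra.

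Let $\omega_z$ be the product cscK metric on $B$ in the class $c_1(L_B)+zc_1(\A)$. Take a nonzero smooth function $f\geq0$ supported in a small ball around $p$. The Lichnerowicz operator of $\omega_z$ has only constants in its kernel. So, for a small $\epsilon>0$ and $z$ near $z_0$, the implicit function theorem gives metrics $\omega'_z$ near $\omega_z$, in the same class, with
$$
\Sc(\omega_z')-\overline{\Sc}=\epsilon(f-\bar f),\qquad \bar f:=\av_{\omega'_z}f>0.
$$
Give $L_B^m\otimes\A^j$ a metric of curvature $m\omega'_{j/m}$. Let $H$ be the $L^2$ product on $V_{m,j}$, and put $N=\dim V_{m,j}$. The expansion (3.3) holds for these bundles uniformly in $j$, since its proof in \cite{BBS} uses only the local weights and H\"ormander's estimate, and not the existence of an $m$-th root of the bundle. Hence
$$
N\mu_H=1-(\epsilon q/2)\,T(f-\bar f)+O(q^2),\qquad \tr T(f)=N\{\bar f+O(q)\}.
$$
Let $A$ be the self-adjoint operator of the filtration on $V_{m,j}$; we have $\|A\|=O(m)$. If the ball was chosen small enough in terms of the constant in (4.9), the Schwarz lemma shows that unit eigenvectors of $A$ with eigenvalue $\geq tm$ are exponentially small on it. Therefore $\tr AT(f)\leq mN\{t\bar f+o(1)\}$. By (3.2),
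$$
e_{m,j}-\bar w_{m,j}\;\geq\;(\epsilon\bar f/2)\,(\bar w_{m,j}/m-t)-o(1).
$$
Choose $t'$ with $t<t'<\bar\Phi(z_0)$. If $\bar w_{m,j}\geq t'm$, this inequality and (4.7) bound $m\bar\Phi(j/m)-\bar w_{m,j}$ below by a positive constant, for all $j/m$ near $z_0$. If $\bar w_{m,j}<t'm$, such a bound is obvious. So the second term of (4.8) stays away from $0$. This contradiction shows that $(M,L)$ is K-stable. \qed

\section{Concluding remarks}

Theorem A applies to every polarized manifold which is the general fibre of a smooth test configuration with cscK central fibre. For such a manifold, asymptotic Chow-stability is independent of the sequence of exponents, and is decided by the signs of finitely many polynomials in $m$. We do not know a comparable statement when the central fibre is singular.

In Theorem C, each fixed nontrivial normal test configuration has positive Chow weight in all large degrees divisible by its exponent. The instability in (a) and (b) comes from configurations which vary with $m$. Uniform K-stability implies the existence of a cscK metric \cite{Tr}, and hence asymptotic Chow-stability; so uniformity cannot be dropped from either implication. Our examples have large dimension, which we have not estimated, and we do not know the least dimension in which they occur.

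\end{document}
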